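\documentclass[12pt]{amsproc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Almost Uniform Spectral Gaps for Generic Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a product of special linear and special affine groups, and let $S$ consist of $k\geq k_0$ Haar-random elements of $\G(\widehat\Z)$. We show that almost surely every connected Cayley graph $\mathrm{Cay}(\G(\Z/q\Z),\pi_q(S))$, where $q\geq2$ is an arbitrary integer, has spectral gap at least $c(S)(\log q)^{-C/\log k}$. Here $k_0$ and $C$ depend only on $\G$. We prove the same bound in every compact semisimple Lie group, with the dimension of the representation in place of $q$. Thus, with a bounded number of generators, the generic spectral gap conjecture holds up to an arbitrarily small power of the logarithm.
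\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact group and let $S=(s_1,\dots,s_k)\in G^k$. The lazy random walk defined by $S$ has step distribution
$$
\mu=\frac12\delta_1+\frac1{4k}\sum_{i=1}^k\big(\delta_{s_i}+\delta_{s_i^{-1}}\big).
$$
For a unitary representation $\rho$ of $G$ we have $0\leq\rho(\mu)\leq1$, and we put $\gap(\rho)=1-\|\rho(\mu)\|$.

We consider two kinds of groups. The first is $G=\G(\widehat\Z)$, where $\G$ is a linear group defined over $\Z$. Writing $\pi_q$ for reduction modulo $q$, we form the Cayley graphs
$$
X_q=\mathrm{Cay}\big(\G(\Z/q\Z),\pi_q(S)^{\pm1}\big),
$$
and we let $\gap(X_q)$ be the gap on the functions of mean zero. The second is a compact connected semisimple Lie group. There we let $\gap_D(S)$ be the minimum of $\gap(\rho)$ over the nontrivial irreducible $\rho$ of dimension at most $D$, or $1$ if there are none.

When $S$ is of arithmetic origin, the method of Bourgain and Gamburd \cite{BG1} gives uniform bounds. Let $\SA_d$ be the special affine group, $\SA_d(R)=\SL_d(R)\ltimes R^d$, where $d\geq2$.

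\begin{thm}[\cite{BV,HS,TZ}]\label{known1}
Suppose that $S$ lies in $\G(\Z)$ and generates a Zariski-dense subgroup, where $\G$ is a simple group, $\SL_2\times\SL_2$ or $\SA_2$. Then the connected components of the graphs $X_q$ form an expander family.
\end{thm}

\begin{thm}[\cite{BG2,BdS}]\label{known2}
Suppose that $S$ has algebraic entries and generates a dense subgroup of a compact simple Lie group. Then $\inf_D\gap_D(S)>0$.
\end{thm}

The conclusion of Theorem \ref{known1} is called \emph{super-approximation}. For square-free $q$ it was proved for all perfect $\G$ by Salehi Golsefidy and Varj\'u \cite{SV}. It implies $\mathrm{Diam}(X_q)=O(\log q)$. Pham and Zhang \cite{PZ} obtained this diameter bound for all $q$ when $\G$ is $\SA_d$ or a product of special linear groups.

All these results use heights: a nontrivial product of $m$ arithmetic generators cannot be closer to the identity than $e^{-Cm}$. They therefore cover only countably many tuples $S$. For a typical tuple one expects the following.

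\begin{conj}\label{conj}
\leavevmode
\begin{enumerate}
\item Let $G$ be a compact connected semisimple Lie group and $k\geq2$. Then $\inf_D\gap_D(S)>0$ for almost every $S\in G^k$.
\item Let $\G$ be a finite product of groups $\SL_d$ and $\SA_d$. Then, for almost every $S\in\G(\widehat\Z)^k$, those graphs $X_q$ which are connected form an expander family.
\end{enumerate}
\end{conj}

Part (1) goes back to Gamburd, Jakobson and Sarnak \cite{GJS}, and Part (2) is its congruence analogue. They are open for every $k$, already for $\SU(2)$ and for $\SL_2(\Z/p^a\Z)$ with $p$ fixed. In $\SU(2)$ there is a zero-one law \cite{Fi,PS}. Kaloshin and Rodnianski \cite{KR} proved the almost sure separation $e^{-Cm^2}$ for words of length $m$, but this is too weak for the method of \cite{BG2}. For prime moduli, random generators are known to expand \cite{BG1,BGGT}, and Becker and Breuillard \cite{BB} recently showed that the exceptions are very sparse.

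At fine scales the available tool is the Solovay--Kitaev procedure. It gives polylogarithmic bounds modulo prime powers \cite{GS,Di}. In Lie groups, Dolgopyat \cite{Do} and Varj\'u \cite{Va} used it to prove that every $S$ generating a dense subgroup satisfies
\begin{equation}\label{polylog}
\gap_D(S)\geq c(S)(\log D)^{-A},\qquad D\geq2,
\end{equation}
with an exponent $A=A(G)>1$.

Our main results say that for generic $S$ the exponent tends to zero with the number of generators. Let $e(q)\leq\log_2q$ denote the largest exponent in the prime factorization of $q$.

\begin{thm}\label{main1}
Let $\G$ be a finite product of groups $\SL_d$ and $\SA_d$. There are $k_0$ and $C$, depending only on $\G$, with the following property. If $k\geq k_0$, then for almost every $S\in\G(\widehat\Z)^k$ there is $c(S)>0$ such that
$$
\gap(X_q)\geq c(S)\,e(q)^{-C/\log k}
$$
for every integer $q\geq2$ for which $X_q$ is connected.
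\end{thm}

\begin{thm}\label{main2}
Let $G$ be a compact connected semisimple Lie group. There are $k_0$ and $C$, depending only on $G$, with the following property. If $k\geq k_0$, then for almost every $S\in G^k$ there is $c(S)>0$ such that
$$
\gap_D(S)\geq c(S)(\log D)^{-C/\log k},\qquad D\geq2.
$$
\end{thm}

For $\G=\SL_d$, the probability that all the graphs $X_q$ are connected tends to $1$ as $k\to\infty$; see \cite{Ma}. Since diameter and mixing time are both $O(\log|X_q|/\gap(X_q))$, Theorem \ref{main1} gives

\begin{cor}
Let $\eta>0$, let $\G$ be as in Theorem \ref{main1}, and let $k\geq k(\G,\eta)$. For almost every $S\in\G(\widehat\Z)^k$, every connected $X_q$ has diameter and mixing time at most $C(S)(\log q)^{1+\eta}$.
\end{cor}

We know of no earlier bound for generic $S$ with an exponent below $1$. Such a bound does not follow from diameter or mixing estimates, even optimal ones. Diameter $O(\log q)$ only gives a gap of order $(\log q)^{-2}$, and mixing in total variation in $O(\log q)$ steps only gives a gap of order $(\log q)^{-1}$.

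The proofs use neither heights nor sum-product theorems. Let $w$ be a word whose derivative at $S$ is onto at some coarse scale. Then the fine digits of $S$, which are independent of the coarse ones, spread $w(S)$ out at all much finer scales. So it suffices to show that words with degenerate derivative are rare. The derivative of a random word is a random walk in $\g^k\rtimes G$. We show that a gap on $G$ alone forces this walk to spread over a number of dimensions proportional to $k$, at a comparable rate (Proposition \ref{key}). This carries a gap from modulus $u$ to modulus about $u^{ck}$, and the loss is a constant factor \emph{independent of $k$}. We do not know how to remove this factor, and for this reason we fall short of Conjecture \ref{conj}.

Several ingredients come from earlier work. Lindenstrauss and Varj\'u \cite{LV1,LV2} deduced gaps for affine walks from gaps for their linear parts by multiplying almost invariant Fourier modes, and Proposition \ref{key} follows this idea. Its second step is the linearity test of \cite{BLR}, analyzed as in \cite{BCHKS}. As in \cite{PZ}, bounded generation by conjugates is what makes the argument uniform in the modulus. We also use the multiplicity argument of Sarnak and Xue \cite{SX}.

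\section{Proof of the main theorems}

\subsection{Notations}

We write $n$ for the dimension of $\G$ or of the Lie group $G$, and $\g$ for its Lie algebra. Constants $c,C$ and implied constants depend only on the group, unless a subscript says otherwise. In particular they do not depend on $k$. The meaning of ``large'' for $q$, $R$ and $D$ may depend on $k$. Compact groups carry their Haar probability measure. A Lie group also carries a bi-invariant metric, and $B(r)$ is the ball of radius $r$ around $1$.

A \emph{random word of length $m$} is a product of $m$ independent letters in the free group on $x_1,\dots,x_k$. Each letter equals $1$ with probability $1/2$, and equals each $x_i^{\pm1}$ with probability $1/(4k)$. Thus $w(S)$ has law $\mu^{*m}$.

Let a group $H$ act on an abelian group $V$, and let $S\in H^k$, $X\in V^k$. The product in $V\rtimes H$ is $(v,g)(v',g')=(v+gv',gg')$. Evaluating a word $w$ at the elements $(X_i,s_i)$ gives an element
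$$
(D_wX,\,w(S))\in V\rtimes H,
$$
and this defines a homomorphism $D_w:V^k\to V$ depending on $S$. For the adjoint action, $D_w$ is the derivative of the word map at $S$.

For a character $\eta$ of $V$ and $z\in H$, we put $\eta^z(v)=\eta(zv)$. If $V$ is Euclidean, we identify the vector $\eta$ with the character $v\mapsto e^{i\langle\eta,v\rangle}$.

\subsection{A rigidity result for twisted random walks}

We treat two settings together.
\begin{enumerate}
\item[(F)] $H$ and $V$ are finite, $W$ is an $H$-invariant group of characters of $V$, and $V'=V/W^\perp$ is its dual.
\item[(L)] $H=G$ is a compact connected semisimple Lie group, $V=\g$, $V'$ is a simple ideal, and $W$ is the closed ball of radius $2$ in $V'$. We map $V$ to $V'$ by orthogonal projection.
\end{enumerate}
We say that a character $\xi$ of $V$ \emph{generates $W$ in $j$ steps} if every $\eta\in W$ can be written as
\begin{equation}\label{generation}
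\eta=\prod_{l=1}^j\xi^{z_l}\,\overline{\xi^{z_l'}},\qquad z_l,z_l'\in H.
\end{equation}

Fix $S\in H^k$, $X\in V^k$, and $\beta=\beta_0*\beta_0$, where $\beta_0$ is a symmetric probability measure on $H$. Let $(Y,y)$ be the following random element of $V\rtimes H$. It equals each of $(X_i,s_i)^{\pm1}$ with probability $1/(4k)$. With the remaining probability $1/2$ we have $Y=0$, and $y$ has law $\beta$. For a character $\eta$ of $V$, define an operator on $L^2(H)$ by
$$
T_\eta f(g)=\E\,\eta(gY)f(gy).
$$
It is self-adjoint with spectrum in $[-1/2,1]$. Its energy form is
$$
\cE_\eta(f)=\langle(1-T_\eta)f,f\rangle=\frac12\,\E\int_H|\eta(gY)f(gy)-f(g)|^2\,dg.
$$
The untwisted form $\cE_1$ does not depend on $X$.

\begin{prop}\label{key}
Suppose that $\xi$ generates $W$ in $j$ steps, and that for some $0<\gamma\leq1$,
\begin{equation}\label{poincare}
\cE_1(f)\geq\gamma\Var(f)\qquad\text{for all }f\in L^2(H).
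\end{equation}
There are $c,C>0$, depending only on $j$ and, in {\rm(L)}, on $G$, such that $\|T_\xi\|>1-c\gamma$ has the following consequence.
\begin{enumerate}
\item In {\rm(F)}, there is a cocycle $a:H\to V'$ such that $X_i=a(s_i)$ in $V'$ for at least $k/2$ indices $i$.
\item In {\rm(L)}, there is $v\in V'$ such that $|X_i-(v-s_iv)|\leq C$ in $V'$ for at least $k/2$ indices $i$.
\end{enumerate}
\end{prop}

Here a cocycle is a map with $a(zz')=a(z)+za(z')$.

\begin{proof}
Put $\epsilon=3j\sqrt c$, which will be a sufficiently small constant. We write $o(1)$ for quantities that tend to $0$ with $\epsilon$, uniformly in all data except $G$. For bounded functions $F,F'$ on a probability space, $F\approx F'$ means $\E|F-F'|=o(1)$.

\medskip
{\bf Step 1.} We construct an almost invariant function for each $\eta\in W$. Choose $f$ with $\|f\|_2=1$ and $\cE_\xi(f)\leq c\gamma$. Since $\cE_1(|f|)\leq\cE_\xi(f)$, we get $\Var|f|\leq c$ from \eqref{poincare}. Hence $\||f|-1\|_2^2\leq2c$.

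The map $t\mapsto t/\max(1,|t|)$ is $1$-Lipschitz on $\mathbb C$ and commutes with rotations. So $h=f/\max(1,|f|)$ satisfies
$$
|h|\leq1,\qquad\|1-|h|\|_2^2\leq2c,\qquad\cE_\xi(h)\leq c\gamma.
$$
For $\eta\in W$ choose a representation \eqref{generation}, measurably in $\eta$, and put
$$
f_\eta(g)=\prod_{l=1}^jh(z_lg)\,\overline{h(z_l'g)}.
$$
From the definition of the energy, functions $F,F'$ bounded by $1$ satisfy
$$
\cE_{\eta^z}(F(z\,\cdot))=\cE_\eta(F),\qquad
\cE_{\eta\eta'}(FF')^{1/2}\leq\cE_\eta(F)^{1/2}+\cE_{\eta'}(F')^{1/2}.
$$
Therefore
\begin{equation}\label{states}
|f_\eta|\leq1,\qquad\|1-|f_\eta|\|_2\leq\epsilon,\qquad\cE_\eta(f_\eta)\leq\epsilon^2\gamma.
\end{equation}
For $\eta,\eta',\eta\eta'\in W$ and $z\in H$, consider the functions
\begin{equation}\label{constants}
f_\eta(g)f_{\eta'}(g)\overline{f_{\eta\eta'}(g)}
\qquad\text{and}\qquad
f_\eta(zg)\overline{f_{\eta^z}(g)}.
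\end{equation}
In both the twists cancel, so their untwisted energy is at most $9\epsilon^2\gamma$. By \eqref{poincare} and \eqref{states}, each is within $O(\epsilon)$ in $L^2(H)$ of a constant of modulus $1$.

\medskip
{\bf Step 2.} We show that $f_\eta(g)$ depends on $\eta$ like a character. For $g,g'\in H$ put $\psi_{g,g'}(\eta)=f_\eta(g)\overline{f_\eta(g')}$. By Step 1, for all $\eta,\eta'$ as above,
\begin{equation}\label{mult}
\psi_{g,g'}(\eta\eta')\approx\psi_{g,g'}(\eta)\psi_{g,g'}(\eta')
\end{equation}
as functions of $(g,g')$.

Let $\Omega=W$ in (F), and let $\Omega$ be the unit ball of $V'$ in (L). By Plancherel's theorem there is a positive measure $\nu_{g,g'}$ on $V'$, of mass at most $1$, such that
$$
\int\eta'(v)\,d\nu_{g,g'}(v)=\E_{\eta\in\Omega}\,1_\Omega(\eta\eta')\,\psi_{g,g'}(\eta\eta')\overline{\psi_{g,g'}(\eta)}.
$$
By \eqref{mult},
\begin{equation}\label{fourier}
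\int\eta'(v)\,d\nu_{g,g'}(v)\approx\psi_{g,g'}(\eta')
\end{equation}
for every $\eta'\in W$ in (F), and for every $\eta'\in V'$ with $|\eta'|\leq\epsilon$ in (L). In particular the left side has modulus $\approx1$.

Average the square of this modulus over these $\eta'$. In (F), the average of $\eta'(v-v')$ vanishes unless $v=v'$. In (L), it is at most $1/2$ unless $|v-v'|=O(1/\epsilon)$. So there is a measurable function $\varphi(g,g')\in V'$ such that $\nu_{g,g'}$ gives mass $\approx1$ to the point $\varphi(g,g')$ in (F), and to a ball of radius $O(1/\epsilon)$ around it in (L).

From now on, let $\eta$ be uniform in $W$ in (F), and uniform in the ball of radius $\epsilon^2$ of $V'$ in (L). Then \eqref{fourier} gives $\psi_{g,g'}(\eta)\approx\eta(\varphi(g,g'))$. By Fubini's theorem we can fix $g'$ so that, with $\varphi(g)=\varphi(g,g')$ and $b_\eta=f_\eta(g')$,
\begin{equation}\label{section}
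f_\eta(g)\approx b_\eta\,\eta(\varphi(g)),\qquad|b_\eta|\approx1,
\end{equation}
as functions of $(\eta,g)$.

\medskip
{\bf Step 3.} We show that $\varphi$ is essentially an affine orbit map. For $v,v'\in V'$, let $v\sim v'$ mean $v=v'$ in (F), and $|v-v'|=O(\epsilon^{-2})$ in (L). Averaging over $\eta$ as above gives the following fact:
\begin{equation}\label{detect}
\eta(v)\approx1\quad\Longrightarrow\quad\PP(v\sim0)=1-o(1),
\end{equation}
whenever $v\in V'$ is random and independent of $\eta$.

Fix $z\in H$ and put $u_z(g)=\varphi(zg)-z\varphi(g)$. The maps $g\mapsto zg$ and $\eta\mapsto\eta^z$ preserve measure, so we may insert \eqref{section} into the second function in \eqref{constants}. We find that $\eta(u_z(g))$ is approximately a function of $\eta$ alone. Hence $\eta(u_z(g)-u_z(g_1))\approx1$ for independent $g,g_1$. By \eqref{detect} there is $a_0(z)\in V'$, which we choose measurably, such that
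\begin{equation}\label{uz}
u_z(g)\sim a_0(z)\quad\text{for $99\%$ of all }g.
\end{equation}
This holds for every $z$. Since $u_{zz'}(g)=u_z(z'g)+zu_{z'}(g)$, it follows that
\begin{equation}\label{cocycle}
a_0(zz')\sim a_0(z)+za_0(z')\quad\text{for all }z,z'\in H.
\end{equation}
Choose $g_0$ such that $u_z(g_0)\sim a_0(z)$ for $99\%$ of all $z$, and write $z=gg_0^{-1}$. With $v_0=a_0(g_0^{-1})+g_0^{-1}\varphi(g_0)$, we obtain
\begin{equation}\label{affine}
\varphi(g)\sim a_0(g)+gv_0\quad\text{for $99\%$ of all }g.
\end{equation}

\medskip
{\bf Step 4.} Let $i$ be uniform in $\{1,\dots,k\}$. The energy bound in \eqref{states} gives $\eta(gX_i)f_\eta(gs_i)\approx f_\eta(g)$. By \eqref{section} and \eqref{detect},
$$
gX_i\sim\varphi(g)-\varphi(gs_i)
$$
with probability $1-o(1)$ over $(i,g)$. For at least $k/2$ indices $i$, this relation holds at some $g$ such that both $g$ and $gs_i$ satisfy \eqref{affine}. For these indices, \eqref{cocycle} gives
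$$
X_i\sim v_0-s_iv_0-a_0(s_i).
$$
In (F), the map $z\mapsto v_0-zv_0-a_0(z)$ is a cocycle, and we are done.

In (L), the function $a_0$ is bounded on some set of measure greater than $1/2$. Every element of $H$ is a product of two elements of this set, so $a_0$ is bounded by \eqref{cocycle}. Let $v_1$ be its mean. Integrating \eqref{cocycle} over $z'$ gives $a_0(z)\sim v_1-zv_1$. We take $v=v_0-v_1$.
\end{proof}

\subsection{Words with degenerate derivative}

First let $\G$ be as in Theorem \ref{main1}, and let $u\geq2$ be an integer. Take $H=\G(\Z/u\Z)$ and $V=\g(\Z/u\Z)$. A character of $V$ is \emph{primitive} if it is nontrivial on $(u/p)V$ for every prime $p\mid u$. A word $w$ is \emph{degenerate modulo $u$} if $\xi\circ D_w=1$ for some primitive $\xi$.

\begin{lem}\label{degfinite}
Suppose that $k\geq2n$ and $\gamma=\gap(X_u)>0$. A random word of length $m$ is degenerate modulo $u$ with probability at most
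$$
u^n\Big(2^k(u/2)^{n-k/2}+u^n(1-c\gamma)^m\Big).
$$
\end{lem}

\begin{proof}
Fix a primitive $\xi$. We claim that it generates in $2n$ steps an invariant group $W$ with $|W|\geq u/2$. By the Chinese Remainder Theorem it suffices to treat each $p^\ell\|u$ separately, and to get $|W|\geq p^\ell$ for odd $p$ and $|W|\geq2^{\ell-1}$ for $p=2$.

Choose a factor $\SL_d$ or $\SA_d$ of $\G$ on which $\xi$ is primitive. We take all $z_l,z_l'$ in this factor, so that the other components of $\xi$ cancel in \eqref{generation}. On this factor,
$$
\xi(Z,v)=\exp\big(2\pi i(\tr(AZ)+bv)/p^\ell\big),
$$
where $A$ is a matrix and $b$ is a row vector, with $b=0$ for $\SL_d$. Let $W$ consist of the characters $\exp(2\pi i\tr(2BZ)/p^\ell)$ with $B\in\mathfrak{sl}_d(\Z/p^\ell\Z)$. This group is invariant and has the required size.

Suppose that $b\not\equiv0\pmod p$. Conjugation by a translation $v$ replaces $(A,b)$ by $(A-vb,b)$. Conjugating first by $\SL_d$, we can make $b$ any standard basis vector. So every matrix $2B$ is reached in $d$ steps, one column at a time.

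Suppose that $b\equiv0\pmod p$. Then $A$ is not scalar modulo $p$, and after a conjugation its entry $A_{21}$ is a unit. Let $E=E_{12}$ and $A(t)=(1+tE)A(1-tE)$. Then
$$
A(t+1)-A(t)-A(1)+A(0)=-2tA_{21}E.
$$
The same combination of the vectors $b(1-tE)$ vanishes. So every multiple of $2E$, and every conjugate of such a multiple, is reached in two steps. Since $\mathfrak{sl}_d(\Z)$ has a basis of conjugates of $\pm E$, the claim follows.

Now take $\beta=\delta_1$, so that \eqref{poincare} holds, and let $X$ be uniform in $V^k$. Then
$$
\PP_w(\xi\circ D_w=1)=\E_X\E_w\,\xi(D_wX)=\E_X\,(T_\xi^m1)(1).
$$
If $\|T_\xi\|\leq1-c\gamma$, then $|(T^m_\xi1)(1)|\leq|H|^{1/2}(1-c\gamma)^m$, and $|H|\leq u^n$. For the other $X$ we use the trivial bound $1$ and Proposition \ref{key}. The group $H$ is generated by at most $n$ elementary matrices and translations, so there are at most $|W|^n$ cocycles $H\to V'$. Hence these $X$ have probability at most $2^k|W|^{n-k/2}$. Summing over the at most $u^n$ choices of $\xi$ proves the lemma.
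\end{proof}

Now let $G$ be a compact connected semisimple Lie group. Put
$$
\sigma(w,S)=\min\{|D_w^*\xi|:\xi\in\g,\ |\xi|=1\}.
$$

\begin{lem}\label{deglie}
Suppose that $k\geq5$, that $R$ is large, and that $\gap_{R^{3n}}(S)\geq\gamma$ with $0<\gamma\leq1/4$. A random word of length $m\leq R^{1/3}$ satisfies
$$
\PP_w\big(\sigma(w,S)\leq1/R\big)\leq CR^{4n}\big(R^{-k/4}+(1-c\gamma)^m\big).
$$
\end{lem}

\begin{proof}
Put $\delta=R^{-2}$, and let $\beta_0$ be uniform on $B(\delta/2)$. By Plancherel's theorem, $\|\rho(\beta)\|=O(\delta^{-n}/\dim\rho)$ for irreducible $\rho$. This is at most $1/2$ when $\dim\rho>R^{3n}$. The operator $1-T_1$ is convolution with $(\delta_1-\mu)+\frac12(\delta_1-\beta)$, so \eqref{poincare} holds.

Fix a unit vector $\xi$. Choose a simple ideal $V'$ in which its component $\xi'$ has norm at least $n^{-1/2}$. The tangent spaces to the adjoint orbit of $\xi'$ span a nonzero ideal, hence span $V'$. So the addition map on $n$ copies of this orbit is a submersion somewhere, and the differences of its values cover a ball around $0$. By compactness, the radius of this ball is bounded below independently of $\xi$. Thus $\xi$ generates $W$ in $O(1)$ steps, using elements of the simple factor belonging to $V'$.

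Let $X\in\g^k$ have independent centered Gaussian coordinates of variance $R^2$. If $\|T_\xi\|>1-c\gamma$, then by Proposition \ref{key} there is a set $I$ of $\lceil k/2\rceil$ indices such that $(X_i)_{i\in I}$, viewed in $(V')^I$, is within $O_k(1)$ of a subspace of dimension at most $\dim V'$. The subspace depends only on $S$ and $I$. So this event has probability $O_k(R^{1-k/2})\leq R^{-k/4}$, and
\begin{equation}\label{upper}
\E_X\langle T_\xi^m1,1\rangle\leq R^{-k/4}+(1-c\gamma)^m.
\end{equation}

Let $\widetilde DX$ be the $V$-component of a product of $m$ independent copies of $(Y,y)$. Integrating over $X$ first, the left side of \eqref{upper} equals
$$
\E\int_G\exp\big(-R^2|(g\widetilde D)^*\xi|^2/2\big)\,dg.
$$
Replacing the steps drawn from $\beta$ by the identity gives a random word $w$ of length $m$. For $g\in B(\delta)$ we have $\|g\widetilde D-D_w\|=O(m^2\delta)=O(1/R)$. Hence the left side of \eqref{upper} is at least $c\,\delta^n\,\PP_w(|D_w^*\xi|\leq2/R)$.

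Finally, $\|D_w\|\leq m$. So $\sigma(w,S)\leq1/R$ implies $|D_w^*\xi|\leq2/R$ for some $\xi$ in a fixed $\delta$-net of the unit sphere. We sum over the $O(\delta^{-n})$ points of the net.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Primes that divide $q$ only once provide no fine digits. For them we need the following lemma. Its proof is the usual leading term argument for identities with constants; compare \cite{To}.

\begin{lem}\label{words}
Let $\omega=g_0y_1g_1\cdots y_Lg_L$ with $L\geq1$. Here the $g_i\in\SL_d(\F_p)$ are fixed, and each $y_i$ is one of several independent uniform variables in $\SL_d(\F_p)$, or the inverse of one. Suppose that the symbols $y_i$ and $y_{i+1}$ are inverse for at most one $i$, and that $g_i$ is not scalar for this $i$. Then $\omega$ is scalar with probability $O_d(L/p)$.
\end{lem}

\begin{proof}
Write each variable as $h(1+tE_{12})h'$. The elements $h,h'$ are uniform and chosen independently for each variable, and $t\in\F_p$ is uniform and common to all variables. This does not change their joint law. Each $y_i$ is now linear in $t$. Its leading coefficient is a column $c_i$ times a row $r_i$, namely
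$$
(he_1)(e_2^Th')\qquad\text{or}\qquad-(h'^{-1}e_1)(e_2^Th^{-1}).
$$
Each $c_i$ and each $r_i$ is a uniform nonzero vector. Unless $y_i$ and $y_{i+1}$ are inverse, $r_i$ and $c_{i+1}$ are independent, so $r_ig_ic_{i+1}=0$ with probability at most $1/p$.

If there is no inverse pair, the $(1,2)$ entry of $\omega$ is a polynomial in $t$ of degree at most $L$. Its coefficient of $t^L$ is $(g_0c_1)_1(r_Lg_L)_2\prod_{i<L}r_ig_ic_{i+1}$, which vanishes with probability $O(L/p)$. When it is nonzero, the polynomial has at most $L$ roots.

Otherwise write $\omega=\omega_1^{-1}g_i\omega_2$, where both $\omega_1$ and $\omega_2$ begin with $y_{i+1}$ and contain no inverse pair. If $\omega$ is scalar, then $g_i\omega_2e_1\wedge\omega_1e_1=0$. The coefficient of $t^L$ in this expression is $g_ic_{i+1}\wedge c_{i+1}$ times $L$ scalars, each of which vanishes with probability at most $1/p$. As $g_i$ is not scalar, $c_{i+1}$ is an eigenvector of $g_i$ with probability at most $d/p$. We conclude as before.
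\end{proof}

We also need a character bound. Suppose that $g\in\G(\F_p)$ has nonscalar linear part in every factor. Then every nontrivial irreducible character $\chi$ of $\G(\F_p)$ satisfies
\begin{equation}\label{gluck}
|\chi(g)|/\chi(1)=O(p^{-1/2}).
\end{equation}
It suffices to check this for one factor. For characters of $\SL_d(\F_p)$ it is a theorem of Gluck \cite{Gl}. An irreducible representation of $\SA_d(\F_p)$ that is nontrivial on the translations is a sum of eigenspaces of equal dimension, one for each nonzero linear form. The element $g$ permutes these eigenspaces and fixes at most a proportion $1/p$ of them.

The \emph{level} of an irreducible representation $\rho$ of $\G(\widehat\Z)$ is the least $q$ such that $\rho$ factors through $\pi_q$. There are at most $q^n$ representations of level $q$, each of dimension at most $q^n$. Fix one of them, with $q$ large. Write $q=q_1q_2$, where $q_1$ is the product of the primes dividing $q$ exactly once. Put
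$$
C_0=24(n+1),\qquad K=\lfloor k/C_0\rfloor,
$$
and take $k_0$ large enough that $K\geq4$.

\medskip
\noindent{\bf Case 1:} $q_2\geq q^{1/2}$.

Let $u=\prod_{p^a\|q_2}p^{\lceil a/K\rceil}$. We show that, with $c_1\in(0,1)$ independent of $k$,
\begin{equation}\label{case1}
\PP_S\big(\gap(\rho)<c_1\gap(X_u)\big)\leq2q^{-n-2}.
\end{equation}
Condition on $\pi_u(S)$. This determines $\gamma=\gap(X_u)$, which we may assume positive. It also determines which words are degenerate modulo $u$.

Suppose that $w$ is not degenerate. By duality there is $p^a\|q_2$ such that, with $\ell=\lceil a/K\rceil$, the image of $D_w$ modulo $p^\ell$ contains $p^{\ell-1}\g(\Z/p^\ell\Z)$. Since $a\geq2$ and $K\geq4$, we have $2\ell\leq a$. Hence the substitution
$$
s_i\longmapsto(1+p^{a-\ell}X_i)s_i,\qquad X_i\in\g(\Z/p^\ell\Z),
$$
in the factor $\G(\Z/p^a\Z)$ preserves the conditional law of $\pi_q(S)$. It replaces $w(S)$ by $(1+p^{a-\ell}D_wX)w(S)$. So the conditional law of $\pi_q(w(S))$ is invariant under the kernel of $\G(\Z/q\Z)\to\G(\Z/(q/p)\Z)$. This normal subgroup has no nonzero fixed vector in $\rho$, because $\rho$ is irreducible of level $q$. Therefore the conditional expectation of $\rho(w(S))$ is zero.

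Take $m=\lceil C_0\log q/(c\gamma)\rceil$, with $c$ as in Lemma \ref{degfinite}. Since $u\geq q^{1/(2K)}$ and $q$ is large,
$$
2^k(u/2)^{n-k/2}\leq u^{-k/4}\leq q^{-C_0/8}.
$$
Lemma \ref{degfinite} now gives
$$
\E\big(\tr\rho(\mu)^m\mid\pi_u(S)\big)\leq q^n\,\PP_w(w\text{ is degenerate})\leq2q^{2n-C_0/8}=2q^{-n-3}.
$$
The operator $\rho(\mu)$ is positive. So by Markov's inequality, $\|\rho(\mu)\|^m\leq q^{-1}$ outside an event of probability $2q^{-n-2}$. This proves \eqref{case1}.

\medskip
\noindent{\bf Case 2:} $q_1>q^{1/2}$.

We show that
\begin{equation}\label{case2}
\PP_S\big(\gap(\rho)<c/k\big)\leq q^{-n-2}.
\end{equation}
The primes dividing $q_1$ may be as small as $\log q$, so Lemma \ref{words} says nothing about general words of length $\log q$. We therefore use words in which some letters are rare. Put $N=\log q$ and
$$
M=\lceil N^{1/4}\rceil,\qquad s=\lceil N^{1/3}\rceil,\qquad\tau=\lceil N^{3/4}/200\rceil.
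$$

Let $\mu_0,\mu_1,\mu_2$ be the lazy walks on the pairs $(x_1,x_2)$, $(x_3,x_4)$, $(x_5,x_6)$, viewed in the group algebra of the free group. The polynomial
$$
\phi_r(t)=\sum_{i\geq0.95r}\binom rit^i(1-t)^{r-i}
$$
maps $[0,1]$ to itself. By Hoeffding's inequality, $\phi_r\leq e^{-cr}$ on $[0,0.94]$ and $\phi_r\geq1-e^{-cr}$ on $[0.99,1]$. By Kesten's theorem, each $\mu_i$ has norm $(2+\sqrt3)/4<0.94$ in the regular representation of the free group. So $\phi_r(\mu_i)$ has norm at most $e^{-cr}$ there. Its $\ell^1$ norm is at most $2^r$.

Let $\alpha\in[0,e^{-cs}]$ be the coefficient of the identity in $\phi_s(\mu_1)$, which is the same as in $\phi_s(\mu_2)$. For $i=1,2$ put
$$
Z_i=\phi_\tau(\mu_0)\,\phi_s(\mu_i)\,\phi_\tau(\mu_0),\qquad
Z_i'=\phi_\tau(\mu_0)\,\big(\phi_s(\mu_i)-\alpha\big)\,\phi_\tau(\mu_0),
$$
and let $\Xi=(Z_2'Z_1')^M$. The preceding bounds give
\begin{equation}\label{norms}
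\|\Xi\|_{\ell^2}\leq e^{-4c\tau M}\leq q^{-c'},\qquad
\|\Xi\|_{\ell^1}\leq2^{4\tau M+2sM}\leq q^{1/60}.
\end{equation}

Every word in the support of $\Xi$ has the form $u_0v_1u_1\cdots v_{2M}u_{2M}$. The $u_i$ are words in $x_1,x_2$ of length at most $2\tau$. The $v_i$ are nontrivial reduced words of length at most $s$, alternately in $x_5,x_6$ and in $x_3,x_4$. Regard the $u_i$ as constants. Then no two consecutive letters are inverse.

Let $w\neq w'$ be two such words, and cancel their common prefix in $\omega=w^{-1}w'$. There are two possibilities. Either $\omega$ is a nontrivial word in $x_1,x_2$ of length at most $4\tau$. Or $\omega$ has between $1$ and $4Ms$ letters from $x_3,\dots,x_6$, with at most one inverse pair, and such a pair encloses a nontrivial word in $x_1,x_2$ of length at most $4\tau$.

Let $p\mid q_1$ with $p\geq N^{9/10}$. Apply Lemma \ref{words} to the word in $x_1,x_2$ just described, and then to $\omega$ with $s_1,s_2$ fixed. We find that $\omega(S)$ has scalar linear part modulo $p$ in some factor with probability $O(N^{3/4}/p)=O(p^{-1/6})$. Write $\rho=\bigotimes_p\rho_p$. By \eqref{gluck},
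$$
\E_S|\tr\rho_p(\omega(S))|\leq p^{-1/7}\dim\rho_p.
$$
The reductions of $S$ at different primes are independent, and the primes below $N^{9/10}$ have product $q^{o(1)}$. So $\E_S|\tr\rho(\omega(S))|\leq q^{-1/15}\dim\rho$. We now evaluate elements of the group algebra at $S$ and apply $\rho$. By \eqref{norms},
\begin{equation}\label{HS}
\E_S\|\rho(\Xi)\|_{HS}^2\leq\big(\|\Xi\|_{\ell^2}^2+q^{-1/15}\|\Xi\|_{\ell^1}^2\big)\dim\rho\leq q^{-c}\dim\rho.
\end{equation}

Put $A_i=\rho(Z_i)$, so that $0\leq A_i\leq1$. Let $P$ be the spectral projection of $Q=A_1^{1/2}A_2A_1^{1/2}$ on $[1/2,1]$. Since
$$
Q^{M+1}=A_1^{1/2}(A_2A_1)^MA_2A_1^{1/2},
$$
the operator $(A_2A_1)^M$ has at least $\tr P$ singular values of size at least $2^{-M-1}$. It differs from $\rho(\Xi)$ by at most $2M\alpha\leq2^{-M-2}$ in norm. Hence $\tr P\leq4^{M+2}\|\rho(\Xi)\|^2_{HS}$.

The law of $P$ is invariant under conjugation by the image of $\rho$. So by Schur's lemma $\E P$ is a scalar, and by \eqref{HS} this scalar is at most $q^{-c_2}$ for some $c_2>0$. Let $J=\lceil(2n+3)/c_2\rceil$, and take $k_0\geq6J$. Disjoint sets of six generators give independent copies $P_1,\dots,P_J$ of $P$. Taking the expectations one at a time,
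$$
\E\|P_1\cdots P_J\|_{HS}^2\leq q^{-c_2J}\dim\rho\leq q^{-n-3}.
$$
Thus $\|P_1\cdots P_J\|<1/2$ outside an event of probability $q^{-n-2}$.

On the other hand, suppose that a unit vector $f$ satisfies $\|\rho(s_i)f-f\|\leq\epsilon$ for all $i\leq6J$. For each $\rho(\mu_i)$, the spectral measure of $f$ gives mass $O(\epsilon^2)$ to $[0,0.99]$. So each of the operators $\rho(\phi_\tau(\mu_0))$ and $\rho(\phi_s(\mu_i))$ moves $f$ by $O(\epsilon+e^{-cs})$. The same then holds for $A_i$, $A_1^{1/2}$, $Q$ and $P$, and likewise for all of $P_1,\dots,P_J$. If $\epsilon$ is a small multiple of $1/J$, this contradicts $\|P_1\cdots P_J\|<1/2$. Hence $\gap(\rho)\geq\epsilon^2/(4k)$, which proves \eqref{case2}.

\medskip
\noindent{\bf Conclusion.}
The probabilities in \eqref{case1} and \eqref{case2} are summable over all $\rho$. By the Borel--Cantelli lemma, for almost every $S$ only finitely many of these events occur. Fix such an $S$. Let $\gamma_i$ be the infimum of $\gap(X_q)$ over the $q\geq2$ for which $X_q$ is connected and $e(q)\leq K^i$.

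Consider a nontrivial irreducible representation $\rho$ of $\G(\Z/q\Z)$, for such a $q$. It has positive gap, since $X_q$ is connected. So the finitely many exceptional $\rho$, and those whose level falls under Case 2, have gap at least some $c_0(S)>0$. Every other $\rho$ falls under Case 1. It satisfies $\gap(\rho)\geq c_1\gap(X_u)$ for a divisor $u$ of $q$ with $e(u)\leq\lceil e(q)/K\rceil$, and $X_u$ is connected. Case 1 does not occur when $q$ is square-free. Therefore
$$
\gamma_0\geq c_0(S),\qquad\gamma_{i}\geq\min\big(c_0(S),\,c_1\gamma_{i-1}\big),
$$
and so $\gamma_i\geq c_0(S)c_1^i$. Taking $i=\lceil\log e(q)/\log K\rceil$ proves the theorem.\qed

\subsection{Proof of Theorem \ref{main2}}

Let $D$ be large, and put
$$
R=D^{4(n+1)/k},\qquad\theta=12n(n+1)/k,
$$
so that $R^{3n}=D^\theta$. We take $k_0$ so large that $R^{4n}\leq D^{1/5}$. Fix $\gamma$ with $(\log D)^{-A-1}\leq\gamma\leq1/4$, where $A$ is the exponent in \eqref{polylog}. Let $m$ be the least even integer above $(n+1)\log D/(c\gamma)$, with $c$ as in Lemma \ref{deglie}. Then $m\leq R^{1/3}$.

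\medskip
{\bf Step 1.} We reduce to a return probability. Let $\rho$ be irreducible with $D\leq\dim\rho\leq2D$. By Weyl's dimension formula its weights have norm $O(D)$. So $\|\rho(g)-1\|\leq1/2$ on $B(r)$, where $r$ is a small constant multiple of $1/D$. Let $\kappa$ be the normalized indicator function of $B(r)$. Plancherel's theorem gives
\begin{equation}\label{plancherel}
\frac D4\,\|\rho(\mu)\|^m\leq\|\mu^{*(m/2)}*\kappa\|_2^2\leq CD^n\mu^{*m}(B(2r)).
\end{equation}

\medskip
{\bf Step 2.} We claim that every word $w$ of length at most $m$ satisfies
\begin{equation}\label{volume}
\PP_S\big(\sigma(w,S)>1/R,\ w(S)\in B(2r)\big)=O_k(R^{3n}D^{-n}).
\end{equation}
Let $S_0=(s_{0,i})$ be a tuple with $\sigma(w,S_0)>1/R$. Near it we use the coordinates $s_i=\exp(X_i)s_{0,i}$ with $|X|\leq r_0=c_k/(Rm^2)$. The map
$$
F(X)=\log\big(w(S)w(S_0)^{-1}\big)
$$
has derivative $D_w$ at $0$, and its second derivatives are $O_k(m^2)$. If $c_k$ is small, it follows that
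$$
|F(X)-F(X')|\geq\frac{|X-X'|}{2R}\qquad\text{whenever }X-X'\in(\ker D_w)^\perp.
$$
So the set where $w(S)\in B(2r)$ meets each slice parallel to the $n$-dimensional space $(\ker D_w)^\perp$ in a set of diameter $O(rR)$. It therefore occupies a proportion $O_k((rR/r_0)^n)=O_k(R^{3n}D^{-n})$ of the coordinate ball. The set where $\sigma(w,S)>1/R$ can be covered by such balls with overlap $O_k(1)$. This proves \eqref{volume}.

\medskip
{\bf Step 3.} Let $\mathcal A$ be the event $\gap_{D^\theta}(S)\geq\gamma$. On this event, Lemma \ref{deglie} gives $\PP_w(\sigma(w,S)\leq1/R)=O(R^{4n}D^{-n-1})$. Together with \eqref{volume}, this yields
$$
\E_S\big(1_{\mathcal A}\,\mu^{*m}(B(2r))\big)\leq D^{-n+1/4}.
$$
Apply Markov's inequality and \eqref{plancherel}. Outside an event of probability $D^{-1/4}$, the event $\mathcal A$ implies $\|\rho(\mu)\|^m=O(D^{-1/2})$. By the choice of $m$, this gives
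\begin{equation}\label{liestep}
\gap_{D^\theta}(S)\geq\gamma\quad\Longrightarrow\quad\gap(\rho)\geq c_3\gamma\ \text{ whenever }D\leq\dim\rho\leq2D,
\end{equation}
with $c_3\in(0,1)$ independent of $k$.

\medskip
{\bf Step 4.} Let $D$ and $\gamma$ run over powers of $2$. For each $D$ there are $O(\log\log D)$ admissible values of $\gamma$. By the Borel--Cantelli lemma, almost every $S$ satisfies \eqref{liestep} for all large $D$ and all these $\gamma$.

Almost every $S$ also generates a dense subgroup. So \eqref{polylog} shows that for large $D$ there is an admissible $\gamma$ between $\frac14\gap_{D^\theta}(S)$ and $\gap_{D^\theta}(S)$. Density also shows that each of the finitely many remaining nontrivial representations has positive gap. Since $\gap_D(S)$ is nonincreasing in $D$, there is $c_0(S)>0$ such that
$$
\gap_D(S)\geq\min\Big(c_0(S),\,\frac{c_3}4\gap_{D^\theta}(S)\Big)\qquad\text{for all real }D\geq2.
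$$
After $\log\log D/\log(1/\theta)+O(1)$ iterations the dimension bound falls below $2$. Hence
$$
\gap_D(S)\geq c(S)(\log D)^{-\log(4/c_3)/\log(1/\theta)}.
$$
As $1/\theta$ is a constant multiple of $k$, the theorem follows.\qed

\end{document}
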